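\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\bdd}[1]{\textsc{RS-BDD}$(#1)$}
\newcommand{\gap}[1]{\textsc{Gap-RS-BDD}$(#1)$}
\newcommand{\ls}{\textsc{Line-Sums}}

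\title{NP-Hardness of Approximate Reed-Solomon Decoding,\\ and Discrete Tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Reed-Solomon code of length $N$ and dimension $K$, interpolation finds a
codeword within distance $N-K$ of any word. Gandikota, Ghazi and Grigorescu
proved that deciding whether some codeword lies within distance $N-K-d$ is
NP-hard for $d\le c\log N/\log\log N$, and Wan and Zhang recently reached
$d=N^{\alpha}$ for every $\alpha<1/2$. Both results concern an exact threshold,
over fields of superpolynomial size.

We show that it is NP-hard to improve on interpolation by even one position,
given that a much closer codeword exists. At every constant rate and in every
fixed characteristic, it is NP-hard to distinguish words at distance at most
$N-K-cN/\log N$ from words at distance exactly $N-K$. When the rate may tend to
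one, it is NP-hard to distinguish distance at most $(1-c)(N-K)$ from distance
exactly $N-K$, where $c>0$ is an absolute constant. Both statements hold over
fields of polynomial size if the second case is relaxed by an arbitrarily small
constant fraction of the gap. In particular, the nearest codeword problem for
Reed-Solomon codes has no polynomial-time approximation scheme unless P${}={}$NP.
All reductions are deterministic.

The proofs start from a problem in discrete tomography: recovering a set of
cells in a cube from its line sums. We encode line sums in the leading
coefficients of a polynomial, in a way that survives a linear number of
arbitrary additional roots.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

How close to a received word can an efficient Reed-Solomon decoder get? The
known hardness results show that one cannot always find the very nearest
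codeword. They leave open whether one can always come within a few positions of
the optimum. In this work we show that one cannot: there are words with a nearby
codeword for which it is NP-hard to do any better than interpolation.

Let $\cD$ be a set of $N$ elements of a finite field $\F$. The Reed-Solomon code
$RS_{\cD,K}$ consists of the evaluations on $\cD$ of the polynomials in $\F[X]$
of degree less than $K$. We write $\Delta(y,RS_{\cD,K})$ for the Hamming
distance from a word $y\in\F^{\cD}$ to the code. Interpolating $K$ coordinates
shows that this distance is at most $N-K$. Words at distance exactly $N-K$ are
called \emph{deep holes}. Efficient algorithms decode every Reed-Solomon code up
to radius $(N-K)/2$ \cite{WB}, and list decode it up to radius $N-\sqrt{NK}$
\cite{GS}.

The Bounded Distance Decoding problem \bdd{d} asks whether
$\Delta(y,RS_{\cD,K})\le N-K-d$. Guruswami and Vardy \cite{GV} proved that it is
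NP-hard for $d=1$. Gandikota, Ghazi and Grigorescu \cite{GGG} extended this to
all $d\le c\log N/\log\log N$, over fields of size $2^{\poly(N)}$. The largest
gap in the literature at constant rate is, to our knowledge, that of Wan and
Zhang \cite{WZ}. They prove NP-hardness for $d=\lfloor N^{\alpha}\rfloor$, for
every rational $\alpha\in(0,1/2)$, at rate tending to $1/2$ and over fields of
size $2^{N^{\Theta(1)}}$. They leave fields of polynomial size open.

None of these theorems excludes an algorithm that misses the optimum by a single
position. We therefore study the following promise problem, where
$1\le h\le d$.

\begin{itemize}
\item[] {\bf Problem} \emph{Gap Bounded Distance Decoding of Reed-Solomon codes}
(\gap{d,h})
\item[] {\bf Input} A set $\cD\subseteq\F$ of size $N$, a word $y\in\F^{\cD}$,
and an integer $K<N$
\item[] {\bf Goal} Distinguish $\Delta(y,RS_{\cD,K})\le N-K-d$ (YES) from
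$\Delta(y,RS_{\cD,K})>N-K-h$ (NO)
\end{itemize}

Hardness of \gap{d,h} implies hardness of \bdd{d'} for every $d'$ with
$h\le d'\le d$. For $h=1$ the NO instances are exactly the deep holes. In the
language of Polynomial Reconstruction, the problem asks whether some polynomial
of degree less than $K$ passes through $K+d$ of the given points, or none passes
through $K+h$ of them.

\subsection{Contributions}

Throughout, NP-hardness is under deterministic polynomial-time many-one
reductions. Our first result concerns codes of constant rate.

\begin{theorem}\label{thm:main}
For every prime $p$ and every rational $R\in(0,1)$ there is $c>0$ such that the
following holds. Let $\eta>0$, and let $d=d(N)$ and $h=h(N)$ be integers,
computable in time $\poly(N)$, such that for all large $N$
\[
N^{\eta}\le d\le c\,\frac{N}{\log N}\qquad\text{and}\qquad 1\le h\le d .
\]
Then \gap{d,h} is NP-hard for codes of length $N$ and dimension
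$K=\lfloor RN\rfloor$, over fields of characteristic $p$ and size $N^{O(d/h)}$.
\end{theorem}

The choices $h=1$ and $h=d$ give the following.

\begin{corollary}\label{cor:main}
With $p$, $R$, $c$ and $K$ as above:
\begin{enumerate}[(a)]
\item Over fields of size $2^{O(N)}$, it is NP-hard to distinguish deep holes
from words at distance at most $N-K-\lfloor cN/\log N\rfloor$. Hence \bdd{d} is
NP-hard for every $1\le d\le cN/\log N$.
\item Over fields of size $\poly(N)$, \bdd{d} is NP-hard for every $d$ as in
Theorem~\ref{thm:main}.
\end{enumerate}
\end{corollary}

Our second result shows that, when the rate is unrestricted, the gap can be a
constant fraction of the covering radius.

\begin{theorem}\label{thm:apx}
There is an absolute constant $c>0$ such that, for every prime $p$, the
following problems are NP-hard over fields of characteristic $p$ and size
$2^{O(N)}$.
\begin{enumerate}[(a)]
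\item Distinguish $\Delta(y,RS_{\cD,K})\le(1-c)(N-K)$ from
$\Delta(y,RS_{\cD,K})=N-K$.
\item Distinguish the case that some codeword agrees with $y$ in at least
$(1+c)K$ positions from the case that none agrees with $y$ in more than $K$
positions.
\end{enumerate}
For every fixed $\eta\in(0,c)$, both problems remain NP-hard over fields of size
$\poly(N)$ if the second cases are relaxed to
$\Delta(y,RS_{\cD,K})\ge(1-\eta)(N-K)$ and to at most $(1+\eta)K$ agreements,
respectively.
\end{theorem}

The distance to a Reed-Solomon code is easy to approximate within a factor of
$2$: run a unique decoder, and interpolate if it fails. By
Theorem~\ref{thm:apx}, the best factor achievable in polynomial time is a
constant strictly greater than $1$, unless P${}={}$NP. We know of no earlier
constant-factor inapproximability result for Reed-Solomon codes.

These theorems fall short of the best conceivable statements. The constant in
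Theorem~\ref{thm:apx} is very small, while unique decoding only rules out
$c\ge1/2$ in part (a). The hard codes have rate tending to $1$ in part (a) and
to $0$ in part (b); at constant rate we lose a factor $\log N$. Finally, we need
extension fields, so the prime-field result of \cite{GGG} is not improved.

The source of hardness is the following problem from discrete tomography. A
\emph{line} of $[n]^3$ is a set of $n$ cells obtained by fixing two coordinates.
For $S,S_0\subseteq[n]^3$, put
\[
\err(S,S_0)=\sum_{\text{lines }\Gamma}\bigl||S\cap\Gamma|-|S_0\cap\Gamma|\bigr|.
\]

\begin{itemize}
\item[] {\bf Problem} \emph{Line sums with gap $\gamma$} (\ls$(\gamma)$)
\item[] {\bf Input} An integer $n\ge100$ in unary, and sets
$\cA,S_0\subseteq[n]^3$ of size at most $n$
\item[] {\bf Goal} Distinguish the case that $\err(S,S_0)=0$ for some
$S\subseteq\cA$ (YES) from the case that $\err(S,S_0)\ge\gamma n$ for all
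$S\subseteq\cA$ (NO)
\end{itemize}

\begin{lemma}\label{lem:ls}
There is a rational $\gamma\in(0,1)$ for which \ls$(\gamma)$ is NP-hard.
\end{lemma}

This follows from the PCP theorem by a standard gadget; see
Section~\ref{sec:ls}. We fix this $\gamma$ for the rest of the paper.

\subsection{Proof Overview}

Our received word comes from a monic polynomial of degree $w$, and the code has
dimension $w-e$. Decoding then asks for a monic polynomial $\Lambda$ of degree
$w$, with $e$ prescribed coefficients after the leading one, that has many roots
in $\cD$. In large characteristic, asking for all $w$ roots to lie in $\cD$ is
the Moments Subset Sum problem of \cite{GGG}.

An approximate decoder may also use \emph{stray} roots, which lie anywhere in
the algebraic closure. The reductions of \cite{GGG,WZ} read a satisfying
assignment off the first moment, and one stray root can give the first moment
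any value. We need an encoding that withstands $\Omega(e)$ stray roots. We also
need the intended solution to have only $O(e)$ roots that depend on the
instance.

\paragraph{Four pools and one determinant.}
We work in $\F_{q^5}$, with a generator $\mu$ whose conjugates are
$g_0,\dots,g_4$. Most of $\cD$ consists of four pools, contained in
$\mu^l\F_q$ for $l=0,1,2,3$. View a multiset of roots as an element $v$ of the
integral group ring of the multiplicative group. We form a $5\times5$
determinant whose first four columns are the Vandermonde columns $(g_i^l)_i$ and
whose last column lists the conjugates of $v$. Roots in the pools contribute
nothing to it. The remaining roots contribute a signed multiset that is too
small to have $e$ trivial leading coefficients, unless it is zero. So the
congruence on $\Lambda$ becomes an exact identity in the group ring, stray roots
included.

\paragraph{From the identity to line sums.}
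Setting $g_0=g_j$ in this identity shows that $v$ and its $j$-th conjugate have
the same sums along geometric progressions of ratio $g_j/g_0$. We embed $[n]^3$
using the three ratios $g_1/g_0$, $g_2/g_0$, $g_3/g_0$, so that these sums are
line sums. Each stray root can repair at most three units of line-sum error.

Conversely, the pools can compensate for replacing $S_0$ by a set with the same
line sums, at the price of $O(n^4)$ stray roots. This price is too high for one
copy of the cube. We therefore place many copies along a progression of ratio
$g_4/g_3$. The errors in a NO instance add up over the copies. The price in a
YES instance telescopes, and is paid only at the two ends.

\paragraph{Approximate completion.}
Each pool must supply a subset with $e$ prescribed leading coefficients. This is
a form of the inhomogeneous Prouhet-Tarry-Escott (PTE) problem of \cite{GGG}. As
in \cite{WZ}, the subset only has to exist. Since we have a gap, we may also
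spend a few stray roots here. We show that an explicit pool of $O(e\log q)$
points then suffices, which gives $d=\Omega(N/\log N)$ without randomness.

\paragraph{From an additive gap to deep holes.}
Finally, we multiply the received word by a polynomial whose coefficients are
linearly independent over $\F_{q^5}$. This raises the dimension of the code
without creating new large agreement sets. We raise it until the NO instances
have no advantage over interpolation.

\subsection{Related Work}

Received words given by low-degree polynomials, and their link to subset sums,
appear in \cite{CM,GGG}. Cheng and Wan \cite{CW07,CW10} used character sums to
produce split polynomials in a prescribed residue class, and reduced discrete
logarithms to decoding. Franco Garrido and Chailloux \cite{FC} discuss
NP-hardness at vanishing rate. The closest work to ours is \cite{WZ}. From it we
take the plan of an explicit pool of auxiliary points, whose useful subsets are
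only shown to exist, and which is invisible to the soundness argument. In
\cite{WZ} the pool is removed by a linear quotient of the first moment. Here it
is removed by a determinant that uses all $e$ coefficients.

On the algorithmic side, Brakensiek, Chen, Putterman, Zhang and Zheng
\cite{BCPZZ}, and subsequently Jeronimo \cite{Jer}, list decode Reed-Solomon
codes over prime fields in polynomial time when $d=\Omega(N)$. In small
characteristic, lists can be superpolynomial just beyond the Johnson radius
\cite{AGG}. For general linear codes, the nearest codeword problem is NP-hard to
approximate within any constant \cite{ABSS}.

Exact reconstruction from three-dimensional line sums is NP-complete \cite{IJ},
and the gadget in Section~\ref{sec:ls} is due to Holyer \cite{Hol}.
Configurations with vanishing line sums were described as multiples of a product
of binomials by Hajdu and Tijdeman \cite{HT}, and were related to the PTE
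problem by Alpers and Tijdeman \cite{AT}. Our estimate for subset products of
several generating sets follows the character argument of Alon, Linial and
Meshulam \cite{ALM}; see also \cite{LMP}.

\section{Preliminaries}\label{sec:prelim}

We write $\agr_K(y)=N-\Delta(y,RS_{\cD,K})$ for the largest number of positions
in which $y$ agrees with a polynomial of degree less than $K$. Fields are
represented by irreducible polynomials. In fixed characteristic, an extension of
any given degree can be constructed in deterministic polynomial time \cite{Sho}.

The following lemma lets us increase the dimension of a decoding instance.

\begin{lemma}\label{lem:raise}
Let $\K$ be a finite field, $\cD\subseteq\K$ and $y\in\K^{\cD}$. Let
$1\le K_0<K$ and $h\ge1$. Put $u=\lceil(K-K_0)/h\rceil$, and let $\F$ be the
extension of $\K$ of degree $u+1$. One can compute in polynomial time a word
$y'\in\F^{\cD}$ such that $\agr_K(y')\ge\agr_{K_0}(y)$, and such that
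$\agr_{K_0}(y)<K+h$ implies $\agr_K(y')<K+h$.
\end{lemma}

\begin{proof}
Let $\theta_0,\dots,\theta_u$ be a basis of $\F$ over $\K$, and put
$a_i=\min(ih,K-K_0)$. Define $A(X)=\sum_i\theta_iX^{a_i}$ and
$y'(x)=A(x)y(x)$. If $\deg f<K_0$, then $\deg(Af)<K$, and $Af$ agrees with $y'$
wherever $f$ agrees with $y$. This proves the first claim.

Suppose that a polynomial of degree less than $K$ agrees with $y'$ on a set $S$
of size $K+h$. Write it as $\sum_i\theta_if_i$ with $f_i\in\K[X]$. Then
$f_i(x)=x^{a_i}y(x)$ for $x\in S$. The polynomial
$X^{a_{i+1}-a_i}f_i-f_{i+1}$ has degree less than $K+h$ and vanishes on $S$, so
it is zero. Hence $f_u=X^{K-K_0}f_0$, which gives $\deg f_0<K_0$. Since $f_0$
agrees with $y$ on $S$, we get $\agr_{K_0}(y)\ge K+h$.
\end{proof}

\paragraph{Divisors.}
Let $q$ be a prime power, let $\K=\F_{q^5}$, and let $\sigma$ be the
automorphism $x\mapsto x^q$ of the algebraic closure $\overline\K$. A
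\emph{divisor} is an element $v=\sum_xv(x)[x]$ of the group ring
$\Z[\overline\K^*]$, in which $[x][x']=[xx']$. We put $\|v\|=\sum_x|v(x)|$, and
we write $v\ge0$ if all coefficients are nonnegative. A finite set is identified
with the sum of its elements. The map $\sigma$ acts by $\sigma[x]=[x^q]$. Define
\[
\Phi(v)=\prod_x(1-xT)^{v(x)}\in1+T\,\overline\K[[T]],\qquad
\cI_e=\{v:\Phi(v)\equiv1\bmod T^{e+1}\}.
\]

\begin{lemma}\label{lem:ideal}
The set $\cI_e$ is an ideal, and $\sigma\cI_e\subseteq\cI_e$. If $v\in\cI_e$ and
$\|v\|\le e$, then $v=0$.
\end{lemma}

\begin{proof}
We have $\Phi(v+v')=\Phi(v)\Phi(v')$ and $\Phi([x]v)(T)=\Phi(v)(xT)$. Also,
$\Phi(\sigma v)$ is obtained by applying $\sigma$ to the coefficients of
$\Phi(v)$. This proves the first sentence. For the second, write $v=v_+-v_-$,
where $v_+,v_-\ge0$ have disjoint supports. The polynomials $\Phi(v_+)$ and
$\Phi(v_-)$ have degree at most $e$ and are congruent modulo $T^{e+1}$. So they
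are equal, and $v_+=v_-=0$.
\end{proof}

Let $U_e$ be the multiplicative group $1+T\F_q[T]$ modulo $T^{e+1}$, which has
order $q^e$. Let $\cJ_\kappa$ be the set of the $q^\kappa$ polynomials in
$1+T\F_q[T]$ of degree at most $\kappa$.

\section{Reduction from \ls{} to \textsc{Gap-RS-BDD}}\label{sec:reduction}

Fix the prime $p$. Let $(n,\cA,S_0)$ be an instance of \ls$(\gamma)$, and let
$d\ge32n^4$ be an integer. Define
\begin{equation}\label{eq:params}
\ell=\Bigl\lceil\frac{6d}{\gamma n}\Bigr\rceil,\qquad
\lambda=\ell n,\qquad e=360\lambda,\qquad
\eps=10^{-5}\gamma,\qquad\kappa=\lceil3\eps e\rceil .
\end{equation}
Here $\ell$ will be the number of copies of the cube. These choices satisfy
\begin{equation}\label{eq:ineq}
6d/\gamma\le\lambda\le7d/\gamma,\qquad e\le2520\,d/\gamma,\qquad4\kappa\le d/2 .
\end{equation}
Let $q=p^m$ be any power of $p$ with $q\ge(4e)^{1/\eps}$. Let $\mu$ generate
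$\K^*=\F_{q^5}^*$, and put $g_i=\mu^{q^i}$ for $0\le i\le4$. Generators of
$\F_q^*$ and $\K^*$ can be found in time $\poly(q)$.

\paragraph{The pools.}
The auxiliary points must have the following covering property.

\begin{definition}
Let $V\subseteq\F_q^*$ and let $b$ be an integer. The pair $(V,b)$ is
\emph{complete} if every element of $U_e$ is congruent to $\Phi(S)\cdot H$
modulo $T^{e+1}$, for some $S\subseteq V$ with $|S|=b$ and some
$H\in\cJ_\kappa$.
\end{definition}

The next theorem is proved in Section~\ref{sec:pte}.

\begin{theorem}\label{thm:complete}
There is a constant $k=k(p)$ such that the following pairs are complete, for all
sufficiently large $e$ and all $q=p^m\ge(4e)^{1/\eps}$.
\begin{enumerate}[(a)]
\item $(\F_q^*,2e)$ and $(\F_q^*,q-1-2e)$.
\item $(V,b)$, where $V$ consists of consecutive powers of a generator of
$\F_q^*$, and $2kme\le b\le|V|-2kme$.
\end{enumerate}
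\end{theorem}

\paragraph{The cell points.}
Let
\[
\cL=\Bigl\{\sum_{l=0}^3[\mu^l]\,u_l\;:\;u_l\in\Z[\K^*],\ \sigma u_l=u_l\Bigr\}.
\]
This group contains every subset of $\bigcup_{l=0}^3\mu^l\F_q^*$. The four
cosets in this union are disjoint. In Section~\ref{sec:points} we construct, in
time $\poly(q)$, a set $C\subseteq\K^*$ and a divisor $W\in\Z[\K^*]$ with the
following properties.

\begin{enumerate}[Property (1):]
\item $|C|=\ell|\cA|$, and $C$ is disjoint from $\mu^l\F_q^*$ for $0\le l\le3$.
\item In a YES instance, there are a subset $C'\subseteq C$ of size $\ell|S_0|$
and a divisor $E\in\Z[\K^*]$ with $E\ge0$ and $\|E\|\le d/2$, such that
$C'+E-W\in\cL$.
\item In a NO instance, $C'+J-W\notin\cL+\cI_e$ for every subset
$C'\subseteq C$ and every divisor $J\ge0$ with $\|J\|<2d$.
\end{enumerate}

Property (2) gives completeness and Property (3) gives soundness. Note that $J$
in Property (3) may be supported anywhere in $\overline\K^*$.

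\paragraph{The decoding instance.}
Let $(V_l,b_l)$, for $0\le l\le3$, be complete pairs with $b_l\ge e$. Define
\begin{equation}\label{eq:NK}
\cD=C\cup\bigcup_{l=0}^3\mu^lV_l,\qquad
N=\ell|\cA|+\sum_l|V_l|,\qquad
K=\ell|S_0|+\sum_lb_l-d .
\end{equation}
By Property (1), $|\cD|=N$. Put $w=K+2d$ and $K_0=w-e$, so that $1\le K_0<K$.
Let $F\in\K[X]$ be the monic polynomial of degree $w$ such that $T^wF(1/T)$ is
the truncation of $\Phi(W)$ modulo $T^{e+1}$. The received word is
$y(x)=-F(x)$ for $x\in\cD$.

\begin{lemma}[Main]\label{lem:main}
In a YES instance, $\agr_{K_0}(y)\ge K+d$. In a NO instance,
$\agr_{K_0}(y)\le K$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given an instance of \ls$(\gamma)$, choose a sufficiently large $N=\poly(n)$
with $N^\eta\ge32n^4$. Let $d=d(N)$ and $h=h(N)$. Then $e=O(N/\log N)$, so
$4e\le N$. Let $q$ be the least power of $p$ with $q\ge N^{1/\eps}$.

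Choose sizes $|V_0|,\dots,|V_3|$ that differ by at most one, and integers
$b_0,\dots,b_3$ that differ by at most one, so that \eqref{eq:NK} holds with the
chosen $N$ and with $K=\lfloor RN\rfloor$. Let each $V_l$ consist of consecutive
powers of a generator of $\F_q^*$. Since $\ell|\cA|$, $\ell|S_0|$ and $d$ are
$o(N)$, we have
\[
b_l=\Bigl(\frac R4+o(1)\Bigr)N,\qquad
|V_l|-b_l=\Bigl(\frac{1-R}4+o(1)\Bigr)N .
\]
Moreover $2kme=O(d\log N)$, with a constant depending only on $p$. So if $c$ is
small enough in terms of $p$ and $R$, the four pairs are complete by
Theorem~\ref{thm:complete}(b), and $b_l\ge e$.

Apply Lemma~\ref{lem:raise} to the word $y$ of Lemma~\ref{lem:main}. We obtain a
word $y'$ with $\agr_K(y')\ge K+d$ in a YES instance and $\agr_K(y')<K+h$ in a
NO instance. Since $K-K_0<e=O(d)$, the field has size $q^{O(d/h)}=N^{O(d/h)}$.
All steps take time $\poly(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
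Take $d=32n^4$, increased if necessary to the constant that makes $e$ large
enough for Theorem~\ref{thm:complete}. Let $q$ be the least power of $p$ with
$q\ge(4e)^{1/\eps}$, and let $V_l=\F_q^*$ for every $l$. Then $N\ge q$ and
$N=\poly(n)$. Put $c=\gamma/25000$, so that $d\ge9ce$ by \eqref{eq:ineq}.

For part (a), take $b_l=q-1-2e$. Then $N-K=8e+\ell(|\cA|-|S_0|)+d$ lies in
$[7e,9e]$, so $c(N-K)\le d\le N-K$. For part (b), take $b_l=2e$. Then
$K=8e+\ell|S_0|-d$ lies in $[7e,9e]$, so $cK\le d\le K$. The pairs are complete
by Theorem~\ref{thm:complete}(a).

Now combine Lemmas~\ref{lem:main} and~\ref{lem:raise}. With $h=1$, the NO
instances have $\agr_K(y')=K$, and the field has size $q^{O(e)}=2^{O(N)}$. With
$h=\lceil\eta d\rceil$, they have $\agr_K(y')<K+\eta d$, and the field has size
$q^{O(1/\eta)}=\poly(N)$.
\end{proof}

We now derive the main lemma from the three properties.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
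As $f$ ranges over the polynomials in $\K[X]$ of degree less than $K_0$, the sum
$\Lambda=F+f$ ranges over all monic polynomials of degree $w$ with
\begin{equation}\label{eq:cong}
T^w\Lambda(1/T)\equiv\Phi(W)\pmod{T^{e+1}} .
\end{equation}
The positions where $f$ agrees with $y$ are the roots of $\Lambda$ in $\cD$.

Consider a YES instance. Take $C'$ and $E$ from Property (2), and write
$C'+E-W=\sum_l[\mu^l]u_l$ with $\sigma u_l=u_l$. The series $\Phi(u_l)$ has
coefficients in $\F_q$. Since $(V_l,b_l)$ is complete, there are
$Y_l\subseteq V_l$ of size $b_l$ and $H_l\in\cJ_\kappa$ with
$\Phi(Y_l)H_l\equiv\Phi(u_l)^{-1}$ modulo $T^{e+1}$. Substituting $\mu^lT$ for
$T$ in these congruences shows that
\[
\Lambda^*(T)=\Phi(C'+E)\prod_{l=0}^3\Phi([\mu^l]Y_l)\,H_l(\mu^lT)
\]
is congruent to $\Phi(W)$. It is a polynomial over $\K$ with constant term $1$,
and its degree is at most $(K+d)+d/2+4\kappa\le w$. Hence
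$\Lambda=X^w\Lambda^*(1/X)$ is monic of degree $w$ and satisfies
\eqref{eq:cong}. It vanishes on $C'\cup\bigcup_l\mu^lY_l$, which is a subset of
$\cD$ of size $K+d$.

Now suppose that some $\Lambda$ satisfying \eqref{eq:cong} has more than $K$
distinct roots in $\cD$. Write the divisor of its nonzero roots as $C'+Y+J$.
Here $C'$ is its set of roots in $C$, the set $Y$ consists of its roots in
$\bigcup_l\mu^lV_l$, and $J\ge0$ collects all other roots and all excess
multiplicities. Then $\|J\|<w-K=2d$ and $Y\in\cL$. By \eqref{eq:cong} we have
$C'+Y+J-W\in\cI_e$. By Property (3), the instance is not a NO instance.
\end{proof}

\subsection{Constructing the set $C$ and the divisor $W$}\label{sec:points}

We describe $C$ and $W$ through the ring of Laurent polynomials
$\cR=\Z[Z_0^{\pm1},\dots,Z_4^{\pm1}]$. As for divisors, $\|\cdot\|$ denotes the
sum of the absolute values of the coefficients. For $a\in\Z^5$, write
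$Z^a=\prod_iZ_i^{a_i}$ and $|a|=\max_i|a_i|$, and define the point
\[
z_a=\mu^{\lfloor q/4\rfloor}\prod_{i=0}^4g_i^{a_i}\in\K^* .
\]
Let $\pi:\cR\to\Z[\K^*]$ be the additive map with $\pi(Z^a)=[z_a]$. It satisfies
$\pi(Z_iP)=[g_i]\,\pi(P)$ for all $P\in\cR$.

For a cell $x\in[n]^3$ and a set $S\subseteq[n]^3$, put
\[
M(x)=\prod_{j=1}^3(Z_j/Z_0)^{x_j},\qquad M(S)=\sum_{x\in S}M(x).
\]
The $\ell$ copies of the cube are indexed by the terms of
\[
L=\sum_{s=0}^{\ell-1}(Z_4/Z_3)^s .
\]
The cost at the two ends will be covered by
\[
B=n\,Z_0^{-3}\,(Z_4+Z_1)(Z_4+Z_2)\,Z_3\bigl((Z_4/Z_3)^{\ell}+1\bigr)
\prod_{j=1}^3\sum_{i=0}^{n-1}(Z_j/Z_0)^i ,
\]
which has nonnegative coefficients and $\|B\|=8n^4$. Finally, define
\begin{equation}\label{eq:CW}
C=\pi\bigl(L\,M(\cA)\bigr),\qquad
W=\pi\bigl(L\,M(S_0)\bigr)+\sigma^{-4}\pi(B).
\end{equation}
Every monomial $Z^a$ that occurs in $L\,M([n]^3)$ or in $B$ has
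$|a|\le3n+\ell+3\le\lambda$.

\section{Verifying Properties (1), (2), (3)}\label{sec:props}

We first check that $\pi$ is faithful on a large box, and that the conjugates of
this box are disjoint.

\begin{claim}\label{claim:distinct}
The points $\sigma^iz_a$, for $0\le i\le4$ and $|a|\le50\lambda$, are pairwise
distinct.
\end{claim}

\begin{proof}
The map $a\mapsto\prod_ig_i^{a_i}=\mu^{\sum_ia_iq^i}$ is injective on
$|a|\le(q-2)/2$. Indeed, the difference $a'$ of two such vectors has
$|\sum_ia'_iq^i|<q^5-1$, and this sum vanishes only if $a'=0$. Now $\sigma^iz_a$
is the image of the $i$-th cyclic shift of $a+(\lfloor q/4\rfloor,0,0,0,0)$.
Since $q\ge(4e)^2$, this vector lies in the range of injectivity and has exactly
one entry larger than $50\lambda$. The position of that entry determines $i$,
and then the vector determines $a$.
\end{proof}

\subsection{Proof of Property (1)}

The monomials $M(x)(Z_4/Z_3)^s$ are distinct for distinct pairs $(x,s)$. By
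Claim~\ref{claim:distinct}, $C$ is therefore a set of $\ell|\cA|$ points. If
$z_a\in C$ and $0\le l\le3$, then $\mu^{-l}z_a=z_{a-(l,0,0,0,0)}$ is not fixed
by $\sigma$, by the same claim. Hence $z_a\notin\mu^l\F_q^*$.\qed

\subsection{Proof of Property (2)}

Let $S\subseteq\cA$ have the same line sums as $S_0$. In particular
$|S|=|S_0|$. Put $\delta=1_S-1_{S_0}$. In the expansion of
$\prod_{j=1}^3\bigl((Z_j/Z_0)^{x_j}-1\bigr)$, every term other than $M(x)$ is
independent of some coordinate of $x$. Such a term vanishes when summed against
$\delta$. Hence
\[
M(S)-M(S_0)=\sum_x\delta(x)\prod_{j=1}^3\bigl((Z_j/Z_0)^{x_j}-1\bigr)
=\alpha\prod_{j=1}^3(Z_0-Z_j),
\]
where
\[
\alpha=-Z_0^{-3}\sum_x\delta(x)\prod_{j=1}^3\sum_{i=0}^{x_j-1}(Z_j/Z_0)^i .
\]
Since $|S|,|S_0|\le n$, every coefficient of $\alpha$ has absolute value at most
$n$.

Consider the cubic polynomial over $\cR$
\[
P(X)=L\,\alpha\,(X-Z_1)(X-Z_2)(X-Z_3)=\sum_{l=0}^3\alpha_lX^l .
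\]
We have $P(Z_0)=L\,(M(S)-M(S_0))$ and $P(Z_1)=P(Z_2)=P(Z_3)=0$. At $Z_4$ the sum
$L$ telescopes:
\[
P(Z_4)=\alpha\,(Z_4-Z_1)(Z_4-Z_2)\,Z_3\bigl((Z_4/Z_3)^{\ell}-1\bigr).
\]
So each coefficient of $P(Z_4)$ is bounded in absolute value by the
corresponding coefficient of $B$. Put
\[
C'=\pi\bigl(L\,M(S)\bigr),\qquad E=\sigma^{-4}\pi\bigl(B+P(Z_4)\bigr).
\]
Then $C'\subseteq C$ has size $\ell|S_0|$. Also $E\ge0$ and
$\|E\|\le16n^4\le d/2$.

Let $u_l=\sum_{i=0}^4\sigma^{-i}\pi(\alpha_l)$. This divisor is fixed by
$\sigma$, because $\sigma$ has order $5$ on $\K$. Since $\sigma^{-i}g_i=\mu$, we
obtain
\[
\sum_{l=0}^3[\mu^l]u_l
=\sum_{i=0}^4\sigma^{-i}\pi\Bigl(\sum_{l=0}^3\alpha_lZ_i^l\Bigr)
=\pi(P(Z_0))+\sigma^{-4}\pi(P(Z_4))=C'+E-W .
\]
Thus $C'+E-W\in\cL$.\qed

\subsection{Proof of Property (3)}

Let $C'\subseteq C$ and $J\ge0$ with $\|J\|<2d$, and suppose that
\[
v=C'+J-W\in\cL+\cI_e .
\]
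We show that the instance is not a NO instance. Note that
$\|v\|\le2\lambda+8n^4+2d\le3\lambda$. We first turn the congruence into an
exact identity.

\begin{claim}\label{claim:det}
For a divisor $v'$, let $\Psi(v')$ be the determinant, over
$\Z[\overline\K^*]$, of the $5\times5$ matrix with rows
\[
\bigl(1,\ [g_i],\ [g_i^2],\ [g_i^3],\ \sigma^iv'\bigr),\qquad0\le i\le4 .
\]
Then $\Psi(v)=0$.
\end{claim}

\begin{proof}
The map $\Psi$ is additive. If $v'=[\mu^l]u$ with $0\le l\le3$ and
$\sigma u=u$, then $\sigma^iv'=[g_i^l]u$. The last column is then a multiple of
an earlier column, so $\Psi(v')=0$. Thus $\Psi$ vanishes on $\cL$. By
Lemma~\ref{lem:ideal}, it maps $\cI_e$ into $\cI_e$. Hence $\Psi(v)\in\cI_e$.

The determinant has $120$ terms, each of which is, up to sign, a translate of a
conjugate of $v$. So $\|\Psi(v)\|\le120\|v\|\le e$, and Lemma~\ref{lem:ideal}
gives $\Psi(v)=0$.
\end{proof}

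Next we lift this identity to $\cR$, where we can cancel nonzero factors. The
five divisors $\sigma^iv$ have at most $15\lambda$ points in their supports
altogether. Consider the $15\lambda+1$ disjoint shells $\{a:r<|a|\le r+3\}$ with
$r=\lambda+3t$ and $0\le t\le15\lambda$. They lie in the box
$|a|\le50\lambda$, on which $a\mapsto z_a$ is injective. So for one such $r$,
all the $\sigma^iv$ vanish at every $z_a$ with $r<|a|\le r+3$. Fix this $r$, and
define
\[
v_i=\sum_{|a|\le r}(\sigma^iv)(z_a)\,Z^a\in\cR,\qquad0\le i\le4 .
\]

\begin{claim}\label{claim:lines}
For $j=1,2,3$, we have $v_0\equiv v_j\pmod{Z_0-Z_j}$.
\end{claim}

\begin{proof}
Let $\widetilde\Psi\in\cR$ be the determinant of the matrix with rows
$(1,Z_i,Z_i^2,Z_i^3,v_i)$. We first show that $\widetilde\Psi=0$. Its
coefficient at $Z^a$ is a fixed integer combination of the coefficients of the
$v_i$ at the monomials $Z^{a-a'}$, with $a'\in\{0,1,2,3\}^5$. The same
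combination of the values $(\sigma^iv)(z_{a-a'})$ equals $\Psi(v)(z_a)$, which
is zero. If $|a-a'|>r$ for all $a'$, then all the coefficients involved are
zero. Otherwise $|a-a'|\le r+3$ for all $a'$. By the choice of $r$, the
coefficient of $v_i$ at $Z^{a-a'}$ is then $(\sigma^iv)(z_{a-a'})$. In both
cases $\widetilde\Psi$ has coefficient zero at $Z^a$.

Now set $Z_0=Z_j$. The quotient ring is the ring of Laurent polynomials in
$Z_1,\dots,Z_4$, which is an integral domain. Subtracting row $j$ from row $0$
leaves the row $(0,0,0,0,v_0-v_j)$. Expanding along it gives
\[
(v_0-v_j)\prod_{1\le i<i'\le4}(Z_{i'}-Z_i)=0
\]
in the quotient ring. The product is nonzero, so $v_0-v_j=0$ there.
\end{proof}

It remains to identify $v_0,\dots,v_3$. There are sets
$S^{(0)},\dots,S^{(\ell-1)}\subseteq\cA$ such that
$C'=\pi\bigl(\sum_s(Z_4/Z_3)^sM(S^{(s)})\bigr)$. Put
\[
Q=\sum_{s=0}^{\ell-1}(Z_4/Z_3)^s\bigl(M(S^{(s)})-M(S_0)\bigr),\qquad
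J_i=\sum_{|a|\le r}J(\sigma^{-i}z_a)\,Z^a .
\]
By \eqref{eq:CW}, we have $v=\pi(Q)-\sigma^{-4}\pi(B)+J$. By
Claim~\ref{claim:distinct}, the first summand contributes only to $v_0$, and the
second only to $v_4$. Therefore
\[
v_0=Q+J_0,\qquad v_j=J_j\quad(j=1,2,3).
\]
The same claim gives $\sum_{i=0}^4\|J_i\|\le\|J\|$.

Let $Q_j$ be the image of $Q$ under the substitution $Z_0=Z_j$. By
Claim~\ref{claim:lines}, $Q_j$ is also the image of $J_j-J_0$, so
$\|Q_j\|\le\|J\|$. Under this substitution, the monomials $M(x)(Z_4/Z_3)^s$ and
$M(x')(Z_4/Z_3)^{s'}$ become equal exactly when $s=s'$ and the cells $x,x'$
agree outside coordinate $j$. So the coefficients of $Q_j$ are the differences
between the line sums of the sets $S^{(s)}$ and those of $S_0$, in direction
$j$. Hence
\[
\sum_{s=0}^{\ell-1}\err(S^{(s)},S_0)=\sum_{j=1}^3\|Q_j\|\le3\|J\|<6d\le\gamma\ell n .
\]
Some $S^{(s)}\subseteq\cA$ thus has $\err(S^{(s)},S_0)<\gamma n$, and the
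instance is not a NO instance.\qed

\section{Proof of the Helper Lemma~\ref{lem:ls}}\label{sec:ls}

We use the hardness of bounded three-dimensional matching, in the following
form.

\begin{theorem}[Petrank \cite{Pet}]\label{thm:petrank}
There are constants $\beta\in\mathbb N$ and $\gamma_0>0$ for which the following
problem is NP-hard. The input is a family of three-element subsets of a set
$\Omega$, in which every element lies in at most $\beta$ triples. The goal is to
distinguish the case that some subfamily partitions $\Omega$ from the case that
every subfamily of disjoint triples leaves at least $\gamma_0|\Omega|$ elements
uncovered.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:ls}]
Triangulate the torus $\Z_9^2$ by the \emph{up} triangles
$\{(i,j),(i+1,j),(i,j+1)\}$ and the \emph{down} triangles
$\{(i+1,j),(i,j+1),(i+1,j+1)\}$. Every edge lies in one triangle of each kind.
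Color the vertex $(i,j)$ by $i-j\bmod3$, so that every triangle has all three
colors. Remove the up triangles based at $(0,0)$, $(3,0)$ and $(6,0)$, keeping
their vertices and edges. We call these three triangles \emph{ports}, and we
call the edges that are not on a port \emph{private}.

Distinct ports share no vertex, and no edge joins two of them. The remaining
triangles are connected through private edges. Indeed, all triangles of the
torus are connected through edges, and a path through a port can be rerouted
through the five other triangles at one of its vertices.

For each $u\in\Omega$, create a triangle $\tau_u$ on three new vertices, one of
each color. For each triple in the family, take a new copy of the torus, and
identify its ports with the triangles $\tau_u$ of the three elements, preserving
colors. Every private edge has an endpoint that belongs to its copy alone, so
private edges of different copies remain distinct.

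Put $n=100\beta|\Omega|$, and number the vertices by distinct elements of $[n]$.
Listing its vertices by color turns a triangle into a cell of $[n]^3$, and an
edge into a line. Let $\cA$ consist of all down triangles and all remaining up
triangles. Let $S_0$ consist of the remaining up triangles and the triangles
$\tau_u$. Both sets have size at most $n$, and $S_0$ covers every edge exactly
once. Therefore, for $S\subseteq\cA$, we have $\err(S,S_0)=0$ if $S$ covers every
edge exactly once. In general, $\err(S,S_0)$ is at least the number of edges
that $S$ does not cover exactly once. Call such edges \emph{wrong}.

If a subfamily partitions $\Omega$, take the down triangles in the copies of its
triples, and the remaining up triangles in all other copies. This leaves no
wrong edge.

Conversely, suppose that $S\subseteq\cA$ leaves $t$ wrong edges. Call a copy
\emph{clean} if none of its private edges is wrong. By connectivity, in a clean
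copy $S$ consists either of all down triangles or of all remaining up triangles.
In the first case call the triple \emph{selected}. Call an element $u$
\emph{good} if no edge of $\tau_u$ is wrong and all copies attached to $\tau_u$
are clean. At most $3t$ elements are not good, and every good element lies in
exactly one selected triple.

The selected triples that consist of good elements are therefore disjoint. An
element that they leave uncovered is not good, or shares a triple with an
element that is not good. So at most $3t(2\beta+1)$ elements are uncovered. In
the second case of Theorem~\ref{thm:petrank}, this forces
\[
\err(S,S_0)\ge t\ge\frac{\gamma_0\,n}{300\beta(2\beta+1)} .\qedhere
\]
\end{proof}

\section{Existence of Approximate PTE Solutions in Small Pools}\label{sec:pte}

In this section we prove Theorem~\ref{thm:complete}. We use the following
consequence of Weil's Riemann hypothesis for curves. It is the second bound of
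\cite[Lemma~4.1]{LW}, for the modulus $T^{e+1}$ and characters that are trivial
on the constants.

\begin{theorem}[Weil]\label{thm:weil}
For every nontrivial character $\chi$ of $U_e$ and every $\kappa\ge0$,
\[
\Bigl|\sum_{H\in\cJ_\kappa}\chi(H)\Bigr|\le\binom{e-1}{\kappa}q^{\kappa/2}.
\]
\end{theorem}

It implies that two moderately large subsets of $U_e$, together with
$\cJ_\kappa$, cover the whole group. Recall that $\kappa=\lceil3\eps e\rceil$
and $q\ge(4e)^{1/\eps}$. Call a subset of $U_e$ \emph{large} if it has at least
$q^{(1-\eps)e}$ elements.

\begin{lemma}\label{lem:mix}
If $\cX_1,\cX_2\subseteq U_e$ are large, then $\cX_1\cX_2\cJ_\kappa=U_e$.
\end{lemma}

\begin{proof}
Count the representations of a given element by orthogonality of characters. The
trivial character contributes $|\cX_1||\cX_2|q^{\kappa-e}$. By
Theorem~\ref{thm:weil}, Cauchy-Schwarz and Parseval, the other characters
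contribute at most $2^eq^{\kappa/2}\sqrt{|\cX_1||\cX_2|}$ in absolute value. The
ratio of the first quantity to the second is at least
$2^{-e}q^{\kappa/2-\eps e}\ge(q^{\eps/2}/2)^e>1$.
\end{proof}

For $Y\subseteq\F_q^*$, let $\cX(Y,b)\subseteq U_e$ be the set of classes of
$\Phi(S)$, over all $S\subseteq Y$ of size $b$. We need small explicit sets $Y$
for which some $\cX(Y,b)$ is large. Call a set of $me$ consecutive powers of a
generator of $\F_q^*$ a \emph{window}.

\begin{lemma}\label{lem:window}
For every window $I$, the elements $1-xT$ with $x\in I$ generate $U_e$.
\end{lemma}

\begin{proof}
Let $\mathcal N=\{j\in[e]:p\nmid j\}$. Send $H\in U_e$ to the coefficients of
$T^j$ in $-TH'/H$, for $j\in\mathcal N$. This is a homomorphism
$U_e\to\F_q^{\mathcal N}$ that kills $p$-th powers and maps $1-xT$ to
$(x^j)_{j\in\mathcal N}$. The subgroup $U_e^p$ of $p$-th powers has order
$q^{\lfloor e/p\rfloor}$, and hence index $q^{|\mathcal N|}$. So if the vectors
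$(x^j)_j$ with $x\in I$ span $\F_q^{\mathcal N}$ over $\F_p$, then the elements
$1-xT$ generate $U_e/U_e^p$. Since $U_e$ is a finite $p$-group, they then
generate $U_e$.

If the vectors do not span, there are $c_j\in\F_q$, not all zero, such that
\[
\mathrm{Tr}_{\F_q/\F_p}\Bigl(\sum_{j\in\mathcal N}c_jx^j\Bigr)
=\sum_{j\in\mathcal N}\sum_{i=0}^{m-1}c_j^{p^i}x^{jp^i}=0
\qquad\text{for all }x\in I .
\]
The exponents $jp^i$ are distinct modulo $q-1$. Indeed, a coincidence would give
$jp^i\equiv j'$ for some $j,j'\in\mathcal N$ and $0<i\le m/2$. Since
$e\sqrt q<q-1$, this means $jp^i=j'$, which is impossible. There are at most
$me$ exponents, and $I$ consists of $me$ consecutive powers of a generator. By
the Vandermonde determinant, all $c_j$ vanish, a contradiction.
\end{proof}

\begin{lemma}\label{lem:growth}
There is a constant $k=k(p)$ such that the following holds for all sufficiently
large $e$. If $Y$ is a union of $k$ disjoint windows, then $\cX(Y,b)$ is large
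for some $b$.
\end{lemma}

\begin{proof}
Choose $s$ with $p^s\ge3/\eps$. Then choose $k$ so large that
\[
\sum_{\zeta\in\mathbb C,\ \zeta^{p^s}=1}\Bigl|\frac{1+\zeta}2\Bigr|^{2k}\le p^{\eps/3}.
\]
This is possible because the sum tends to $1$ as $k\to\infty$. The group
$G=U_e/U_e^{p^s}$ has order at least $q^{(1-\eps/3)e}$, and its characters take
values in the $p^s$-th roots of unity.

Let $I_1,\dots,I_k$ be the windows. For a character $\chi$ of $G$, put
\[
\rho_i(\chi)=\prod_{x\in I_i}\Bigl|\frac{1+\chi(1-xT)}2\Bigr|^2 .
\]
By Lemma~\ref{lem:window}, $\chi$ is determined by its values on any one window.
Hence
\[
\sum_\chi\rho_i(\chi)^k\le(p^{\eps/3})^{me}=q^{\eps e/3}.
\]
Let $S$ and $S'$ be independent uniformly random subsets of $Y$. By Parseval and
the inequality of arithmetic and geometric means,
\[
\Pr[\Phi(S)=\Phi(S')\text{ in }G]
=\frac1{|G|}\sum_\chi\prod_{i=1}^k\rho_i(\chi)
\le\frac1{|G|}\sum_\chi\frac1k\sum_{i=1}^k\rho_i(\chi)^k
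\le q^{-(1-2\eps/3)e}.
\]
So $\Phi(S)$ takes at least $q^{(1-2\eps/3)e}$ values in $G$, and hence in
$U_e$. There are $kme+1$ possible sizes of $S$, and this number is at most
$q^{\eps e/3}=p^{\eps me/3}$ for large $e$. One of the sizes gives a large set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
(a) Split $\F_q^*$ into two sets $Y_1,Y_2$, each of size at least $q/4$. By
unique factorization, distinct subsets of size $e$ give distinct elements of
$U_e$. Therefore
\[
|\cX(Y_i,e)|=\binom{|Y_i|}{e}\ge\Bigl(\frac q{4e}\Bigr)^e\ge q^{(1-\eps)e}.
\]
Since $\Phi(Y_i\setminus S)=\Phi(Y_i)/\Phi(S)$, the set $\cX(Y_i,|Y_i|-e)$ has
the same size. Lemma~\ref{lem:mix} now shows that both pairs are complete.

(b) Choose disjoint sets $Y_1,Y_2\subseteq V$, each a union of $k$ disjoint
windows. By Lemma~\ref{lem:growth}, there are $b_1,b_2\le kme$ such that
$\cX(Y_1,b_1)$ and $\cX(Y_2,b_2)$ are large. The hypothesis on $b$ lets us fix a
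set $Y_3\subseteq V\setminus(Y_1\cup Y_2)$ of size $b-b_1-b_2$. Given
$u\in U_e$, apply Lemma~\ref{lem:mix} to $u/\Phi(Y_3)$. We get
$u=\Phi(S_1\cup S_2\cup Y_3)\cdot H$ in $U_e$, where $S_i\subseteq Y_i$ has size
$b_i$ and $H\in\cJ_\kappa$.
\end{proof}

\section{Conclusion}

The best approximation factor for the distance to a Reed-Solomon code lies
strictly above $1$ and is at most $2$, unless P${}={}$NP. Determining it is the
main question left by this work. In particular, we do not know whether deep
holes can be distinguished efficiently from words at distance at most
$(1/2+\eta)(N-K)$.

It is also open whether Theorem~\ref{thm:main} extends to $d=\Omega(N)$ in small
characteristic. Our pools cannot achieve this: a pool of at most $N$ points has
at most $2^N$ subsets, so completeness forces $e=O(N/\log q)$. Finally, our
soundness argument depends on the Frobenius map, and it would be interesting to
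obtain similar results over prime fields.

\end{document}
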